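\documentclass[11pt,reqno]{amsart}
\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage[mathscr]{euscript}
\usepackage{hyperref}
\allowdisplaybreaks

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}

\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\renewcommand{\setminus}{\smallsetminus}
\renewcommand{\subset}{\subseteq}
\newcommand{\eqdef}{\stackrel{\mathrm{def}}{=}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\e}{\varepsilon}
\newcommand{\one}{\mathbf{1}}
\newcommand{\BM}{\mathrm{BM}}
\newcommand{\GL}{\mathsf{GL}}
\newcommand{\Id}{\mathsf{I}}
\newcommand{\sR}{\mathscr{R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\bc}{\mathbf{c}}
\newcommand{\sfA}{\mathsf{A}}
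\newcommand{\sfF}{\mathsf{F}}
\newcommand{\sfG}{\mathsf{G}}
\newcommand{\sfJ}{\mathsf{J}}
\newcommand{\sfM}{\mathsf{M}}
\newcommand{\sfO}{\mathsf{O}}
\newcommand{\sfQ}{\mathsf{Q}}
\newcommand{\sfS}{\mathsf{S}}
\newcommand{\sfT}{\mathsf{T}}
\newcommand{\sfU}{\mathsf{U}}
\newcommand{\sfV}{\mathsf{V}}
\newcommand{\sfW}{\mathsf{W}}
\newcommand{\sfZ}{\mathsf{Z}}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Tr}{trace}

\title{On the radius of the Banach--Mazur compactum of all convex bodies}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle
\vspace{-2em}
\begin{abstract}
We prove that there is a convex body in $\R^n$ whose Banach--Mazur distance from every convex body in $\R^n$ is $O(n\sqrt{\log\log n/\log n})$, and that no convex body achieves $o(n/\log n)$.
\end{abstract}

\section{Introduction}

Let $L\subset\R^n$ be a convex body, with no symmetry assumed. John~\cite{Joh48} proved that $L$ lies between an ellipsoid and its concentric dilate by a factor $n$, and for a simplex this factor cannot be lowered. Would some other model body do better than the Euclidean ball $B^n$? To make this precise, recall that the Banach--Mazur distance $d_\BM(K,L)$ between convex bodies $K,L\subset\R^n$ is the least $R\ge1$ for which there are an invertible affine map $\sfT$ and a point $z\in L$ with
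$$
L\subset \sfT K\subset z+R(L-z).
$$
Set\footnote{We write $A\lesssim B$ or $B\gtrsim A$ if $A\le CB$ for a universal constant $C$, and $A\asymp B$ if $A\lesssim B\lesssim A$. Logarithms are natural, $[k]=\{1,\ldots,k\}$, and $|S|$ is the cardinality of a finite set $S$. Operator norms are Euclidean, and vectors are multiplied coordinatewise.}
$$
\sR(K)\eqdef\sup_L d_\BM(K,L)\qquad\mathrm{and}\qquad \sR_n\eqdef\inf_K\sR(K),
$$
where $K$ and $L$ range over all convex bodies in $\R^n$. Thus, $\sR_n$ is the radius of the Banach--Mazur compactum of convex bodies, or equivalently the best factor in a theorem of John's type when the model body may be chosen freely.

If only origin-symmetric bodies are considered, then the answer is classical. The ball is within $\sqrt n$ of all of them~\cite{Joh48}, and Gluskin's theorem~\cite{Glu81} that the diameter is of order $n$ shows that no other body does better by more than a constant factor. Bourgain and Szarek~\cite{BS88} found centers that are equally good and are far from being Euclidean. The cube is not one of them. Friedland, Naor and Youssef~\cite{FNY26} proved that it is within $O(n^{2/3})$ of every symmetric body, and Friedland~\cite{Fri26} showed that the exponent $2/3$ is optimal.

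Without symmetry, the natural candidates all give the same order as John's theorem. By Gordon, Litvak, Meyer and Pajor~\cite{GLMP04}, $\sR(K)=n$ for every centrally symmetric $K$, and by Lassak~\cite{Las11} the simplex satisfies $n\le\sR(\Delta^n)\le n+2$. In the plane one can do better: Brodiuk, Palko and Prymak~\cite{BPP18} proved that $\sR_2\le 117/70$. In high dimensions, Rudelson~\cite{Rud00} bounded the diameter of the compactum by $n^{4/3}(\log n)^{O(1)}$, and Bizeul and Klartag~\cite{BK25} improved this to $n(\log n)^{O(1)}$. The diameter is therefore the same as in the symmetric case up to logarithmic factors, which might suggest that the radius is too. To our knowledge, however, nothing better than
$$
\sqrt n\le \sR_n\le n
$$
was known for the order of $\sR_n$; these are the bounds that follow from $d_\BM(\Delta^n,B^n)=n=\sR(B^n)$. We refer to the survey~\cite[Section~3]{LS26} for more background. Our main result shows that neither end gives the correct order:

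\begin{theorem}\label{thm:main}
For every $n\ge3$ we have
$$
\frac{n}{\log n}\lesssim \sR_n\lesssim n\sqrt{\frac{\log\log n}{\log n}}.
$$
\end{theorem}

By the upper bound, one body approximates all convex bodies better than the ball does, by a factor that tends to infinity. So, in contrast to the symmetric setting, the ball is not an asymptotic center of the compactum, and neither is the simplex or any centrally symmetric body. By the lower bound, the gain is at most logarithmic. Together with~\cite{BK25}, it determines the radius of \emph{every} convex body up to logarithmic factors: $\sR(K)=n^{1+o(1)}$ uniformly in $K$.

The lower bound is the case $M=1$ of the following estimate, which is sharp (see Remark~\ref{rem:sharp}).

\begin{theorem}\label{thm:cover}
Suppose that $n$ is sufficiently large and $1\le R\le n/(300\log n)$. If every convex body in $\R^n$ is at Banach--Mazur distance at most $R$ from one of the convex bodies $K_1,\ldots,K_M$, then
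$$
\log\log M\ge \frac{n}{100R}.
$$
\end{theorem}

Theorem~\ref{thm:main} leaves open the power of the logarithm, which it places between $1/2$ and $1$. We suspect that $n/\log n$ is the true order, but we have not proved this. Also, the body that gives the upper bound is not explicit.

\subsection*{On the proof of Theorem~\ref{thm:main}}
Theorem~\ref{thm:cover} is a counting argument, in the spirit of~\cite{LRT14,Pis15}. What the absence of symmetry contributes is an amplification. If one takes the join of $k$ copies of a low-dimensional body, then any center of homothety gives weight at most $1/k$ to some copy, so a change of constant size in the low-dimensional body costs a factor of order $k$. The short proof is in Section~\ref{sec:lower}.

For the upper bound, we will choose an affine image $\widetilde L\ni0$ of each convex body $L$ such that
\begin{equation}\label{eq:goal}
\widetilde L\subset R\widetilde{L'}\qquad\text{for all convex bodies }L,L'\subset\R^n,
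\end{equation}
where $R\lesssim n\sqrt{\log\log n/\log n}$. This suffices, because the closed convex hull $K$ of the union of all the bodies $\widetilde L$ then satisfies $\widetilde L\subset K\subset R\widetilde L$ for every $L$. Independent random rotations would separate the bodies in a small family, but there are far too many bodies for this. Instead, the position of $L$ will encode local information about $L$. When two bodies are compared, the parts where their information differs become almost orthogonal, and the parts where it agrees are controlled by the trivial inclusion $L\subset L$.

From now on $n$ is larger than a suitable universal constant. We fix
\begin{equation}\label{eq:parameters}
N\eqdef 2n,\qquad \e\eqdef n^{-\frac1{10}},\qquad s\eqdef\max\Big\{2^k:\ k\in\mathbb N,\ 2^k\log 2^k\le \frac{\log n}{500}\Big\}.
\end{equation}
Thus $s\asymp\log n/\log\log n$, and we may assume that $s\ge64$.

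The first step provides coordinates. It combines John's theorem with a swap argument for a maximal determinant. Such an argument is the key step of~\cite{FNY26}, and it is also known from the construction of volumetric spanners~\cite{HK16,BMV23}.

\begin{lemma}\label{lem:position}
Every convex body in $\R^n$ has an affine image $L$ for which there are $u_1,\ldots,u_N\in L$, a positive definite matrix $\sfF$, and $p_1,\ldots,p_{n^2}\in\e^{-1}B^n$ such that
\begin{equation}\label{eq:position}
\sum_{i=1}^N u_i\otimes u_i+\sfF^2=\Id_n\qquad\mathrm{and}\qquad \frac{1}{\e n}\sfF B^n\subset L\subset B^n\cap\conv\{p_1,\ldots,p_{n^2}\}.
\end{equation}
\end{lemma}

In the coordinates $x\mapsto(\langle x,u_i\rangle)_{i=1}^N$, the points of $L$ lie in $B^N$. An affine function $\phi$ that is nonnegative on $L$ gives the nonnegative vector $(\phi(u_i))_{i=1}^N$. A suitable choice of the center of homothety makes this vector bounded in $\ell_1^N$, and makes its mass negligible on any small set of coordinates that we prescribe. The next lemma, which is the heart of the proof, solves the resulting version of~\eqref{eq:goal} in a space of much larger dimension. For $y\in\R^N$ and $S\subset[N]$, write $y(S)=\sum_{i\in S}y_i$. Given $X\subset B^N$ and $H\subset[N]$, set
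\begin{equation}\label{eq:def Y}
Y(X,H)\eqdef\Big\{y\in[0,\infty)^N:\ \|y\|_1\le1,\quad y(H)\le\frac1{s^2},\quad \inf_{x\in X}\langle x,y\rangle\ge-\frac1{s^2}\Big\}.
\end{equation}

\begin{lemma}\label{lem:code}
There is a finite set $\Xi$ with $\log|\Xi|\le n^{1/10}$ for which the following holds. To every compact set $X\subset B^N$ that contains $0$ one can assign a set $H_X\subset[N]$ of size $\lfloor N/s^2\rfloor$ and a linear isometry $\sfV_X:\R^N\to\R^\Xi$ whose matrix has $s$ nonzero entries in each column, in such a way that any two such sets $X,X'$ satisfy
\begin{equation}\label{eq:code}
\forall x\in X,\ \forall y\in Y(X',H_{X'}),\qquad \langle \sfV_Xx,\sfV_{X'}y\rangle\ge-\frac{32}{\sqrt s}.
\end{equation}
\end{lemma}

To prove Lemma~\ref{lem:code}, we decompose the large coordinates of $y$ into pieces that are almost nonnegative on $X'$ and that belong to a hypergraph of small degree. The $i$th column of $\sfV_X$ records the balls of radii $1,\ldots,s$ around $i$ in the hypergraph of $X$. Consequently, $\sfV_X^*\sfV_{X'}$ is diagonal, and its $i$th entry is proportional to the radius up to which the two hypergraphs agree near $i$. (This is the quantity by which rooted graphs are compared in local convergence~\cite{BS01}.) The radius of agreement varies slowly, so it is almost constant on each piece.

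It remains to return to dimension exactly $n$. Since $\log|\Xi|$ is much smaller than $n$, a Gaussian map from $\R^\Xi$ to $\R^n$ nearly preserves the relevant scalar products, as in~\cite{JL84}. We need more than this: invertible maps, control of their inverses, and a choice that works for many bodies at once.

\begin{lemma}\label{lem:compress}
Let $\Xi$ and $\cA$ be finite sets with $\log|\Xi|\le n^{1/10}$ and $\log|\cA|\le n^4$. For each $\alpha\in\cA$, let $P_\alpha$ be the convex hull of $n^2$ points of $\e^{-1}B^n$, and let $\sfW_\alpha:\R^n\to\R^\Xi$ and $\sfF_\alpha:\R^n\to\R^n$ be linear maps with $\sfW_\alpha^*\sfW_\alpha+\sfF_\alpha^*\sfF_\alpha=\Id_n$. Then there are $\{\sfT_\alpha\}_{\alpha\in\cA}\subset\GL_n(\R)$ such that for all $\alpha,\beta\in\cA$ we have $\|\sfT_\beta^{-1}\sfT_\alpha\|\le4/\e$, and
\begin{equation}\label{eq:compress}
\langle\sfT_\beta^{-1}\sfT_\alpha x,a\rangle\ge\min\big\{0,\langle\sfW_\alpha x,\sfW_\beta a\rangle\big\}-O(\sqrt\e)
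\end{equation}
whenever $x\in P_\alpha\cap 2B^n$ and $a\in2B^n$ satisfies $\|\sfW_\beta a\|_1\le\e^{-1/2}$ and $\|\sfF_\beta a\|_2\le\e$.
\end{lemma}

The three lemmas are proved in Sections~\ref{sec:position}--\ref{sec:compress}, and they are combined in Section~\ref{sec:deduction}.

\section{Proof of Theorem~\ref{thm:cover}}\label{sec:lower}

Set $k=\lfloor6R\rfloor+1$ and $m=\lfloor n/k\rfloor-1$. Then $m\ge n/(7R)-2\ge n/(8R)$. Let $\cN\subset S^{m-1}$ be maximal with respect to the requirement that $\langle\theta,\theta'\rangle\le1/2$ for distinct $\theta,\theta'\in\cN$. The caps $\{\xi\in S^{m-1}:\langle\xi,\theta\rangle\ge1/2\}$ with $\theta\in\cN$ cover the sphere, and each has normalized measure at most $e^{-m/8}$ by~\cite[Lemma~2.2]{Bal97}. Hence,
\begin{equation}\label{eq:net size}
|\cN|\ge e^{\frac m8}\ge e^{\frac{n}{64R}}\ge n^4.
\end{equation}

Write $\R^n=(\R\times\R^m)^k\times\R^r$, where $r=n-k(m+1)\ge0$, and denote the coordinates of the $j$th factor $\R\times\R^m$ by $(t_j,\xi_j)$. For $\xi\in\R^m$, let $\xi^{(j)}\in\R^n$ be the point that equals $(1,\xi)$ in that factor and vanishes elsewhere. For each $I\subset\cN$, let $L_I$ be the convex hull of the origin, the standard basis of the last factor $\R^r$, and the set
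$$
\Big\{\xi^{(j)}:\ j\in[k],\ \xi\in I\cup\tfrac12B^m\Big\}.
$$
Then $L_I\subset\sqrt2B^n$ is a convex body.

Let $K$ be one of $K_1,\ldots,K_M$. We will show that $d_\BM(K,L_I)\le R$ for at most $e^{n^3}$ sets $I$. For each such $I$, fix an affine map $\sfT_I$ and a point $z_I\in L_I$ with
$$
L_I\subset\sfT_IK\subset z_I+R(L_I-z_I)\subset[-n,n]^n.
$$
Let $v_0,\ldots,v_n$ be the vertices of a simplex of maximal volume in $K$. By maximality, the barycentric coordinates of every point of $K$ lie in $[-1,1]$. Partition $[-n,n]^n$ into $(2n^4)^n$ cubes of side $n^{-3}$. As $(2n^4)^{n(n+1)}\le e^{n^3}$, if our assertion fails then there are $I\ne I'$ such that $\sfT_Iv_i$ and $\sfT_{I'}v_i$ belong to the same cube for every $i$. So,
\begin{equation}\label{eq:close maps}
\forall p\in K,\qquad\|\sfT_Ip-\sfT_{I'}p\|_2\le(n+1)n^{-\frac52}\le\frac15.
\end{equation}

We may assume that there exists $\theta\in I\setminus I'$. Consider the linear functionals $\phi_j=t_j-2\langle\theta,\xi_j\rangle$, each of which has norm $\sqrt5$. By checking the points that generate $L_{I'}$, we see that $\phi_1,\ldots,\phi_k\ge0$ and $\phi_1+\cdots+\phi_k\le3$ on $L_{I'}$. Choose $j$ with $\phi_j(z_{I'})\le3/k$. The inclusion $\sfT_{I'}K\subset z_{I'}+R(L_{I'}-z_{I'})$ gives
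$$
\forall p\in K,\qquad\phi_j(\sfT_{I'}p)\ge-(R-1)\phi_j(z_{I'})>-\frac12.
$$
On the other hand, $\theta^{(j)}\in L_I$, so $p=\sfT_I^{-1}\theta^{(j)}\in K$. For this point $\phi_j(\sfT_Ip)=-1$, and~\eqref{eq:close maps} gives $\phi_j(\sfT_{I'}p)\le-1+\sqrt5/5<-1/2$, which is a contradiction.

Consequently, $2^{|\cN|}\le Me^{n^3}$. By~\eqref{eq:net size}, this implies that $\log M\ge|\cN|/2\ge e^{n/(100R)}$.\qed

\section{Proof of Lemma~\ref{lem:position}}\label{sec:position}

Begin with an affine image $L_0$ of the given body whose inscribed ellipsoid of maximal volume is $B^n$. By John's theorem~\cite{Joh48} (see also~\cite[Lecture~3]{Bal97}), there are at most $n(n+3)/2\le n^2$ unit vectors $v_j$ and weights $c_j>0$ such that $\langle x,v_j\rangle\le1$ for all $x\in L_0$, and
$$
\sum_jc_jv_j=0,\qquad\sum_jc_jv_j\otimes v_j=\Id_n,\qquad\sum_jc_j=n.
$$
Every $x\in L_0$ is a convex combination of the points $-nv_j$, because
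$$
x=\sum_j\frac{c_j(1-\langle x,v_j\rangle)}{n}(-nv_j).
$$

Choose $w_1,\ldots,w_N\in L_0$ that maximize the determinant of $\sfA=\sum_{i=1}^Nw_i\otimes w_i$; this maximum is positive. Since $\sum_i\langle\sfA^{-1}w_i,w_i\rangle=n$, there is $i$ with $\langle\sfA^{-1}w_i,w_i\rangle\le1/2$. For this $i$, the matrix $\sfA'=\sfA-w_i\otimes w_i$ satisfies $\det\sfA'\ge\frac12\det\sfA$. Replacing $w_i$ by any $x\in L_0$ cannot increase the determinant, so
$$
\big(1+\langle(\sfA')^{-1}x,x\rangle\big)\det\sfA'=\det(\sfA'+x\otimes x)\le\det\sfA\le2\det\sfA'.
$$
Therefore, $\langle\sfA^{-1}x,x\rangle\le\langle(\sfA')^{-1}x,x\rangle\le1$ for every $x\in L_0$.

Now set $\sfM=(\sfA+\e^2n^2\Id_n)^{-1/2}$, and define $L=\sfM L_0$, $u_i=\sfM w_i$, $\sfF=\e n\sfM$ and $p_j=-n\sfM v_j$, with repetitions if needed. We have $\|\sfM\|\le1/(\e n)$, so $\|p_j\|_2\le1/\e$. We have $\sfM^2\preceq\sfA^{-1}$, so $L\subset B^n$. The remaining assertions of~\eqref{eq:position} are immediate.\qed

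\section{Proof of Lemma~\ref{lem:code}}\label{sec:code}

A \emph{pattern} is a nonzero vector $w\in[0,1]^N$ with $\|w\|_1\le1$ whose coordinates are integer multiples of $1/s$. Its \emph{size} is $|\supp w|$, which is at most $s$. A \emph{certificate} is a triple $\bc=(w,\Lambda,b)$ in which
\begin{itemize}
\item $w$ is a pattern;
\item $\supp w\subset\Lambda\subset[N]$ and $|\Lambda|\le s^8$;
\item $b=(b_1,\ldots,b_s)\in[0,1]^s$ has coordinates that are integer multiples of $s^{-2}$.
\end{itemize}
The support and the size of $\bc$ are those of $w$. We write $w_\bc,\Lambda_\bc,b_{\bc,m}$ when $\bc$ needs to be specified. Say that $\bc$ is \emph{valid for} $X\subset B^N$ if
\begin{equation}\label{eq:valid}
\forall x\in X,\ \forall m\in[s],\qquad\langle x,w\rangle\ge-b_m-\frac{\|x\one_\Lambda\|_2^2}{\sqrt m}.
\end{equation}
The point of the quadratic term is that its contributions from disjoint sets $\Lambda$ add up to at most $1/\sqrt m$.

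For $y\in[0,\infty)^N$ with $\|y\|_1\le1$ and $m\in[s]$, define $y^{(m)}\in\R^N$ by
$$
y^{(m)}_i\eqdef\begin{cases}\lfloor sy_i\rfloor/s&\text{if }y_i\ge1/m,\\0&\text{otherwise.}\end{cases}
$$
Then $0\le y^{(1)}\le\cdots\le y^{(s)}\le y$ coordinatewise, and $\|y-y^{(m)}\|_\infty\le1/m$. Thus,
\begin{equation}\label{eq:truncation}
|\supp y^{(m)}|\le m\qquad\mathrm{and}\qquad\|y-y^{(m)}\|_2\le\frac1{\sqrt m}.
\end{equation}

\begin{lemma}\label{lem:decompose}
For every compact $X\subset B^N$ with $0\in X$ there are a set $H\subset[N]$ of size $\lfloor N/s^2\rfloor$ and a family $\cD$ of certificates that are valid for $X$, with the following properties.
\begin{enumerate}[{\rm(i)}]
\item For $i\in[N]$ and $j\in[s]$, at most $s^{24j-12}$ members of $\cD$ of size $j$ contain $i$ in their support.
\item For every $y\in Y(X,H)$ there are $\pi_1,\ldots,\pi_s\subset\cD$ such that for each $m\in[s]$ the sets $\{\Lambda_\bc\}_{\bc\in\pi_m}$ are pairwise disjoint, and
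\begin{equation}\label{eq:decomposition}
\sum_{\bc\in\pi_m}w_\bc=y^{(m)},\qquad\sum_{\bc\in\pi_m}b_{\bc,m}\le\frac1{\sqrt m}.
\end{equation}
Moreover, if $m<s$, then the support of each member of $\pi_m$ is contained in the support of a member of $\pi_{m+1}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $C_j=s^{24j-12}$. For $j=1,\ldots,s$ in turn, we define a family $\cF_j$ of patterns of size $j$, \emph{accept} some of them, and attach a certificate $(w,\Lambda(w),b(w))$ to each accepted pattern $w$. The family $\cD$ will consist of these certificates.

Let $\cF_1$ be the family of all patterns of size $1$. For $j\ge2$, let $\cF_j$ consist of all patterns of the form $w+w'$, where for some $l\in[j-1]$ the patterns $w\in\cF_l$ and $w'\in\cF_{j-l}$ are accepted, have disjoint supports, and satisfy $\Lambda(w)\cap\Lambda(w')\ne\varnothing$.

We examine the members of $\cF_j$ one at a time. At any moment of this stage, call $i\in[N]$ \emph{full} if it belongs to $\Lambda(w')$ for $C_j$ patterns $w'\in\cF_j$ that have already been accepted. Reject the current pattern $w$ if its support contains a full coordinate. Otherwise accept it, and do the following for each $m\in[s]$. Start with $\Lambda_{m,0}=\supp w$. For $r=1,\ldots,s^2$, choose $x_{m,r}\in X$ that attains
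\begin{equation}\label{eq:def beta}
\beta_{m,r}\eqdef\max_{x\in X}\Big(-\langle x,w\rangle-\frac{\|x\one_{\Lambda_{m,r-1}}\|_2^2}{\sqrt m}\Big)\in[0,1],
\end{equation}
and obtain $\Lambda_{m,r}$ by adding to $\Lambda_{m,r-1}$ every coordinate that is not full and at which $x_{m,r}$ exceeds $s^{-2}$ in absolute value. At most $s^4$ coordinates are added in each round. Let $\Lambda(w)$ be the union of all the sets $\Lambda_{m,r}$, so that $|\Lambda(w)|\le s+s^7\le s^8$. Let $b_m(w)$ be $\min_r\beta_{m,r}$, rounded up to a multiple of $s^{-2}$. By~\eqref{eq:def beta}, the resulting certificate is valid for $X$.

A full coordinate is never placed in $\Lambda(w)$. Hence each coordinate lies in $\Lambda(w)$ for at most $C_j$ accepted patterns $w\in\cF_j$, which proves (i). We also have $|\cF_j|\le Ns^{-11}C_j$. For $j=1$ this holds because $|\cF_1|=sN$. For $j\ge2$, counting pairs $(w,w')$ according to a point of $\Lambda(w)\cap\Lambda(w')$ gives
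$$
|\cF_j|\le N\sum_{l=1}^{j-1}C_lC_{j-l}\le Ns^{24j-23}=Ns^{-11}C_j.
$$
So at most $s^8|\cF_j|/C_j\le N/s^3$ coordinates become full during stage $j$. We can therefore choose a set $H$ of size $\lfloor N/s^2\rfloor$ that contains every coordinate that becomes full at some stage.

To prove (ii), fix $y\in Y(X,H)$. Since $y(H)<1/s$, each $y^{(m)}$ vanishes on $H$. Hence no pattern that is supported in $\supp y^{(m)}$ is ever rejected. Starting from $\pi_0=\varnothing$, we construct $\pi_m$ from $\pi_{m-1}$ as follows. First add the pattern $y_i^{(m)}e_i$ for each $i$ that belongs to the support of $y^{(m)}$ but not to that of $y^{(m-1)}$, where $y^{(0)}=0$. Then, as long as two of the current patterns $w,w'$ have $\Lambda(w)\cap\Lambda(w')\ne\varnothing$, replace them by $w+w'$. The supports remain disjoint, and $w+w'$ is again an accepted pattern. Let $\pi_m$ consist of the certificates of the patterns that remain when this process stops. Only the second part of~\eqref{eq:decomposition} still has to be checked.

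Write $v=y-y^{(m)}$, and fix a pattern $w$ that occurs in $\pi_m$. The other patterns of $\pi_m$ vanish on $\Lambda(w)$, so $y=w+v$ on $\Lambda(w)$. Consider the sets $\Lambda_{m,r}$ that were built for $w$. As $\|y\|_1\le1$, there is $r\in[s^2]$ with $y(\Lambda_{m,r}\setminus\Lambda_{m,r-1})\le s^{-2}$. Put $x=x_{m,r}$ and $A=\Lambda_{m,r-1}$. Outside $\Lambda_{m,r}\cup H$ the coordinates of $x$ are at most $s^{-2}$ in absolute value, and $y(H)\le s^{-2}$. Thus the coordinates outside $A$ contribute at most $3s^{-2}$ to $\langle x,y\rangle$, and~\eqref{eq:def Y} gives
$$
-\frac1{s^2}\le\langle x,y\rangle\le\langle x,w\rangle+\|x\one_A\|_2\|v\one_{\Lambda(w)}\|_2+\frac3{s^2}.
$$
Consequently,
$$
b_m(w)\le\beta_{m,r}+\frac1{s^2}\le\|x\one_A\|_2\|v\one_{\Lambda(w)}\|_2-\frac{\|x\one_A\|_2^2}{\sqrt m}+\frac5{s^2}\le\frac{\sqrt m}4\|v\one_{\Lambda(w)}\|_2^2+\frac5{s^2}.
$$
There are at most $s$ such patterns $w$, and the sets $\Lambda(w)$ are disjoint. Using~\eqref{eq:truncation} and $s\ge64$, we conclude that
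\begin{equation*}
\sum_{\bc\in\pi_m}b_{\bc,m}\le\frac{\sqrt m}{4}\|v\|_2^2+\frac5s\le\frac1{4\sqrt m}+\frac5s\le\frac1{\sqrt m}.\qedhere
\end{equation*}
\end{proof}

We now define the isometries of Lemma~\ref{lem:code}. For each $X$, fix $H_X=H$ and $\cD_X=\cD$ as in Lemma~\ref{lem:decompose}. A \emph{chain from} $i\in[N]$ is a finite sequence of certificates such that the support of the first contains $i$, and the supports of any two consecutive ones intersect. Its \emph{cost} is the sum of the sizes of its terms. For $r\in[s]$, let $\cD_X(i,r)$ be the set of all terms of all chains from $i$ that consist of members of $\cD_X$ and have cost at most $r$.

In a chain of cost exactly $r$, the sequence of sizes can be chosen in at most $2^{r-1}$ ways. By part (i) of Lemma~\ref{lem:decompose}, a term of size $j$ can be chosen in at most $s\cdot s^{24j-12}\le s^{24j}$ ways once the preceding term is known. Every term of a chain is the last term of an initial segment of it, so
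$$
|\cD_X(i,r)|\le2^ss^{24s}\le s^{25s}\stackrel{\eqref{eq:parameters}}{\le}n^{\frac1{20}}.
$$
Let $\Xi$ be the set of all triples $(i,r,\mathcal S)$, where $i\in[N]$, $r\in[s]$, and $\mathcal S$ is a set of at most $n^{1/20}$ certificates. The total number of certificates is at most $(N+1)^{s+s^8}(s^2+1)^s<n^{s^9}$. Hence,
$$
\log|\Xi|\le\log(Ns)+n^{\frac1{20}}s^9\log n\le n^{\frac1{10}}.
$$
Define
\begin{equation}\label{eq:def V}
\forall i\in[N],\qquad\sfV_Xe_i\eqdef\frac1{\sqrt s}\sum_{r=1}^se_{(i,r,\cD_X(i,r))}.
\end{equation}
These vectors are orthonormal, so $\sfV_X$ is an isometry.

To prove~\eqref{eq:code}, fix $X,X'$ as well as $x\in X$ and $y\in Y(X',H_{X'})$. By~\eqref{eq:def V},
\begin{equation}\label{eq:diagonal}
\langle\sfV_Xx,\sfV_{X'}y\rangle=\frac1s\langle x,\rho y\rangle,\qquad\mathrm{where}\qquad\rho_i\eqdef\big|\{r\in[s]:\ \cD_X(i,r)=\cD_{X'}(i,r)\}\big|.
\end{equation}
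The equality $\cD_X(i,r)=\cD_{X'}(i,r)$ holds if and only if $\cD_X$ and $\cD_{X'}$ have the same chains from $i$ of cost at most $r$. So $\rho_i$ is the largest $r\in\{0,\ldots,s\}$ for which the latter is true.

Suppose that $\bc\in\cD_{X'}$ has size $j$, and that $i,i'$ belong to its support. If $\rho_i\ge j$, then $\bc\in\cD_X$, since $\bc$ is itself a chain from $i$ of cost $j$. In that case, placing $\bc$ in front of a chain from $i'$, in either family, produces a chain from $i$ in the same family whose cost is larger by $j$. It follows that $\rho_{i'}\ge\rho_i-j$. This inequality is trivial if $\rho_i<j$. Therefore, the number
$$
h(\bc)\eqdef\max\Big\{0,\min_{i\in\supp w_\bc}\rho_i-j\Big\}\in[0,s]
$$
satisfies
\begin{equation}\label{eq:h}
\forall i\in\supp w_\bc,\quad0\le\rho_i-h(\bc)\le2j,\qquad\mathrm{and}\qquad h(\bc)>0\implies\bc\in\cD_X.
\end{equation}

Let $\pi_1,\ldots,\pi_s\subset\cD_{X'}$ be given by part (ii) of Lemma~\ref{lem:decompose}, applied to $X'$ and $y$. If $h(\bc)>0$, then $\bc$ is valid for $X$ by~\eqref{eq:h}. So~\eqref{eq:valid} and~\eqref{eq:decomposition} show that for any $\lambda\ge0$ and any coefficients $\lambda_\bc\in[0,\lambda]$ that vanish whenever $h(\bc)=0$, we have
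\begin{equation}\label{eq:one scale}
\Big\langle x,\sum_{\bc\in\pi_m}\lambda_\bc w_\bc\Big\rangle\ge-\lambda\sum_{\bc\in\pi_m}\Big(b_{\bc,m}+\frac{\|x\one_{\Lambda_\bc}\|_2^2}{\sqrt m}\Big)\ge-\frac{2\lambda}{\sqrt m}.
\end{equation}

We will apply~\eqref{eq:one scale} at every dyadic scale. Set
$$
g_m\eqdef\rho y^{(m)}-\sum_{\bc\in\pi_m}h(\bc)w_\bc.
$$
Each member of $\pi_m$ has size at most $m$, so~\eqref{eq:h} gives $0\le g_m\le2my^{(m)}$ coordinatewise. In particular, $\langle x,g_1\rangle\ge-2$. Suppose that $2m\le s$. For $\bc\in\pi_m$, let $\bc^+$ be the member of $\pi_{2m}$ whose support contains that of $\bc$. By the definition of $h$ we have $h(\bc)\ge h(\bc^+)$, and by~\eqref{eq:h} we have $h(\bc)-h(\bc^+)\le4m$. Now,
$$
g_{2m}-g_m=\sum_{\bc\in\pi_m}\big(h(\bc)-h(\bc^+)\big)w_\bc+g',
$$
where $g'$ is the restriction of $g_{2m}$ to the complement of $\supp y^{(m)}$. Since $0\le g'\le4m(y-y^{(m)})$, we get from~\eqref{eq:truncation} that $\|g'\|_2\le4\sqrt m$. Together with~\eqref{eq:one scale} for $\lambda=4m$, this yields
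$$
\langle x,g_{2m}-g_m\rangle\ge-12\sqrt m.
$$
Summing over $m=1,2,4,\ldots,s/2$ gives
$$
\langle x,g_s\rangle\ge-2-\frac{12(\sqrt s-1)}{\sqrt2-1}\ge-29\sqrt s.
$$
Finally, by~\eqref{eq:one scale} with $m=\lambda=s$, and by~\eqref{eq:truncation},
$$
\langle x,\rho y\rangle=\langle x,g_s\rangle+\Big\langle x,\sum_{\bc\in\pi_s}h(\bc)w_\bc\Big\rangle+\big\langle x,\rho(y-y^{(s)})\big\rangle\ge-29\sqrt s-2\sqrt s-\sqrt s.
$$
In view of~\eqref{eq:diagonal}, this is~\eqref{eq:code}.\qed

\section{Proof of Lemma~\ref{lem:compress}}\label{sec:compress}

We will use the following standard facts (see e.g.~\cite{Ver18}, and~\cite{Mui82} for the last one). If $\sfG$ is an $n\times n$ matrix with independent $N(0,1/n)$ entries, then each of the events $\|\sfG\|>3$ and $\|\sfG e_1\|_2>2$ has probability at most $e^{-n/2}$. If $\theta$ is uniform on $S^{n-1}$, then $\Pr[|\langle\theta,e_1\rangle|>t]\le2e^{-nt^2/2}$, and a $1$-Lipschitz function of $\theta$ deviates from its mean by more than $t$ with probability at most $2e^{-cnt^2}$, where $c>0$ is universal. If $\sfG_0$ is obtained from $\sfG$ by deleting $d$ columns, where $2\le d<n$, then $\E\Tr(\sfG_0^*\sfG_0)^{-1}=n(n-d)/(d-1)$.

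Let $M=n^5$, and let $\Gamma_1,\ldots,\Gamma_M:\R^\Xi\oplus\R^n\to\R^n$ be independent matrices with independent $N(0,1/n)$ entries. Each $\alpha\in\cA$ will choose one of them, somewhat as in Newman's sampling argument~\cite{New91}. With probability $1-o(1)$,
\begin{equation}\label{eq:global event}
\forall k\in[M],\qquad\max_{\xi\in\Xi}\|\Gamma_ke_\xi\|_2\le2\qquad\mathrm{and}\qquad\big\|\Gamma_k|_{\{0\}\oplus\R^n}\big\|\le3.
\end{equation}

Fix $\alpha\in\cA$ and $k\in[M]$. The map $\sfJ=(\sfW_\alpha,\sfF_\alpha):\R^n\to\R^\Xi\oplus\R^n$ is an isometry. Hence $\sfG=\Gamma_k\sfJ$ has independent $N(0,1/n)$ entries, and it is independent of $\sfZ=\Gamma_k(\Id-\sfJ\sfJ^*)$. Write $\sfG=\sfO(\sfG^*\sfG)^{1/2}$ with $\sfO$ orthogonal, and define
\begin{equation}\label{eq:def S T}
\sfS\eqdef\sfG+\e\sfO\qquad\mathrm{and}\qquad\sfT\eqdef(\sfS^*)^{-1}=\sfO\big((\sfG^*\sfG)^{\frac12}+\e\Id_n\big)^{-1}.
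\end{equation}
Then $\|\sfT\|\le1/\e$. Put $\sfQ=\sfT^*\sfT$ and $\tau=(\Tr\sfQ)/n$. We have $\sfQ\preceq(\sfG^*\sfG+\e^2\Id_n)^{-1}$. Deleting $d=\lceil\e n\rceil+1$ columns of $\sfG$ and using eigenvalue interlacing, we get
\begin{equation}\label{eq:tau}
\E\tau\le\frac1n\Big(\frac d{\e^2}+\frac{n(n-d)}{d-1}\Big)\le\frac3\e.
\end{equation}

Say that $k$ is \emph{regular for} $\alpha$ if $\|\sfG\|\le3$, $\tau\le2^{11}/\e$, and
\begin{equation}\label{eq:regular}
\big|\langle\sfQ p,p'\rangle-\tau\langle p,p'\rangle\big|\le1\qquad\mathrm{and}\qquad|\langle\sfT p,\sfZ e_\xi\rangle|\le\e
\end{equation}
for all $\xi\in\Xi$ and all $p,p'$ among the $n^2$ points that generate $P_\alpha$. This event depends only on $\Gamma_k$. For $l\ne k$, say that $k$ \emph{conflicts with} $l$ if for some such $p$ and $\xi$ we have
\begin{equation}\label{eq:conflict}
|\langle\sfT p,\Gamma_le_\xi\rangle|>\e\|\Gamma_le_\xi\|_2.
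\end{equation}

We estimate the probabilities of these events. The law of $\sfQ$ is invariant under orthogonal conjugation. If $\|v\|_2\le2/\e$, then $\theta\mapsto\|v\|_2^2\langle\sfQ\theta,\theta\rangle$ is $8\e^{-4}$-Lipschitz on the sphere, and its mean is $\tau\|v\|_2^2$. Taking $v=p\pm p'$ and polarizing, we see that the first inequality in~\eqref{eq:regular} fails for given $p,p'$ with probability at most $4e^{-cn\e^8/64}$. Next, $\|\sfT p\|_2\le\e^{-2}$. Conditionally on $\sfG$, the variable $\langle\sfT p,\sfZ e_\xi\rangle$ is a centered Gaussian of variance at most $\e^{-4}/n$. So the second inequality in~\eqref{eq:regular} fails for given $p,\xi$ with probability at most $2e^{-n\e^6/2}$. The law of $\sfT p$ is rotation invariant, so~\eqref{eq:conflict} holds for given $p,\xi,l$ with probability at most $2e^{-n\e^6/2}$, even conditionally on $\Gamma_l$.

Here $n\e^8=n^{1/5}$ and $n\e^6=n^{2/5}$, while $\log|\Xi|\le n^{1/10}$. A union bound, together with Markov's inequality for~\eqref{eq:tau}, therefore shows the following. Conditionally on any subfamily of $\{\Gamma_l\}_{l\ne k}$, the probability that $k$ is not regular for $\alpha$ or conflicts with a member of this subfamily is at most $3\cdot2^{-11}+o(1)\le2^{-8}$.

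Call $k$ \emph{good for} $\alpha$ if it is regular for $\alpha$ and conflicts with no $l\ne k$. We claim that
\begin{equation}\label{eq:boost}
\Pr[\text{no }k\in[M]\text{ is good for }\alpha]\le2^{-M}.
\end{equation}
Indeed, suppose that no $k$ is good. For each $k$, choose $l(k)\ne k$ such that either $k$ is not regular or $k$ conflicts with $l(k)$. Color $[M]$ red and blue at random, and keep those red $k$ for which $l(k)$ is blue. This shows that there is $I\subset[M]$ with $|I|\ge M/4$ and $l(I)\cap I=\varnothing$. So every $k\in I$ is not regular or conflicts with an index outside $I$. For a fixed set $I$, these $|I|$ events are independent conditionally on $\{\Gamma_l\}_{l\notin I}$, and each has conditional probability at most $2^{-8}$. There are at most $2^M$ sets $I$, and $2^M(2^{-8})^{M/4}=2^{-M}$. This proves~\eqref{eq:boost}.

Since $|\cA|2^{-M}=o(1)$, we can fix $\Gamma_1,\ldots,\Gamma_M$ so that~\eqref{eq:global event} holds and each $\alpha\in\cA$ has a good index $k(\alpha)$. Let $\sfT_\alpha,\sfS_\alpha,\sfO_\alpha,\sfZ_\alpha$ be the matrices above for this index. Then $\|\sfT_\beta^{-1}\sfT_\alpha\|=\|\sfS_\beta^*\sfT_\alpha\|\le4/\e$.

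Let $x$ and $a$ be as in the statement, and write $k=k(\alpha)$, $l=k(\beta)$ and $\omega=\sfW_\beta a$. By convexity, the first part of~\eqref{eq:regular} gives
\begin{equation}\label{eq:Tx}
\|\sfT_\alpha x\|_2^2\le\frac{2^{11}}{\e}\|x\|_2^2+1\lesssim\frac1\e.
\end{equation}
We have $\sfS_\beta a=\Gamma_l\omega+\Gamma_l(0,\sfF_\beta a)+\e\sfO_\beta a$, and by~\eqref{eq:global event} the last two terms have total norm at most $5\e$. Hence,
$$
\langle\sfT_\beta^{-1}\sfT_\alpha x,a\rangle=\langle\sfT_\alpha x,\sfS_\beta a\rangle\stackrel{\eqref{eq:Tx}}{=}\langle\sfT_\alpha x,\Gamma_l\omega\rangle+O(\sqrt\e).
$$
If $l\ne k$, then $k$ does not conflict with $l$, so $|\langle\sfT_\alpha x,\Gamma_l\omega\rangle|\le2\e\|\omega\|_1\le2\sqrt\e$. If $l=k$, then
$$
\Gamma_k\omega=\sfS_\alpha\sfW_\alpha^*\omega-\e\sfO_\alpha\sfW_\alpha^*\omega+\sfZ_\alpha\omega.
$$
The scalar product of $\sfT_\alpha x$ with the first term equals $\langle\sfW_\alpha x,\omega\rangle$. Its scalar product with the second term is $O(\sqrt\e)$ by~\eqref{eq:Tx}, as $\|\omega\|_2\le2$. Its scalar product with the third term is at most $\e\|\omega\|_1\le\sqrt\e$ in absolute value, by~\eqref{eq:regular}. Thus~\eqref{eq:compress} holds in both cases.\qed

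\section{Deduction of Theorem~\ref{thm:main} from Lemmas~\ref{lem:position}, \ref{lem:code} and~\ref{lem:compress}}\label{sec:deduction}

Since $1\le\sR_n\le n$, we may assume that $n$ is large. The lower bound follows from Theorem~\ref{thm:cover}, so it remains to establish~\eqref{eq:goal} with $R\lesssim n/\sqrt s$.

Replace every convex body by an affine image $L$ as in Lemma~\ref{lem:position}, and fix the corresponding data $u_i$, $\sfF_L=\sfF$ and $p_j$. Define $\sfU_L:\R^n\to\R^N$ by $\sfU_Lx=(\langle x,u_i\rangle)_{i=1}^N$. By~\eqref{eq:position}, we have $\sfU_L^*\sfU_L+\sfF_L^2=\Id_n$. So $X_L=\sfU_LL$ is a compact subset of $B^N$ that contains $0$. With the notation of Lemma~\ref{lem:code}, put $H=H_{X_L}$ and
$$
\sfW_L\eqdef\sfV_{X_L}\sfU_L,\qquad z_L\eqdef\frac13\Big(0+\frac1N\sum_{i=1}^Nu_i+\frac1{|H|}\sum_{i\in H}u_i\Big)\in L.
$$
Then $\sfW_L^*\sfW_L+\sfF_L^2=\Id_n$. Since $\|\sfU_L^*\|\le1$, we also have
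\begin{equation}\label{eq:small center}
\|z_L\|_2\le|H|^{-\frac12}\le n^{-\frac13}.
\end{equation}
Consider the following dilate of the polar body of $L-z_L$:
$$
L^\sharp\eqdef\Big\{a\in\R^n:\ \langle x-z_L,a\rangle\ge-\frac1{3N}\ \text{for all }x\in L\Big\}.
$$

Fix $a\in L^\sharp$. The affine function $\phi(x)=\langle x-z_L,a\rangle+1/(3N)$ is nonnegative on $L$, and $\phi(z_L)=1/(3N)$. Writing $y=(\phi(u_i))_{i=1}^N\in[0,\infty)^N$, we get from the definition of $z_L$ that
\begin{equation}\label{eq:center identity}
N\phi(0)+\|y\|_1+\frac N{|H|}y(H)=1.
\end{equation}
In particular, $\|y\|_1\le1$, $y(H)\le s^{-2}$ and $\phi(0)\le1/N$. As $\sfU_La=y-\phi(0)\one_{[N]}$, we also get
\begin{equation}\label{eq:Ua}
\|\sfU_La\|_1\le1\qquad\mathrm{and}\qquad\|\sfU_La-y\|_2\le N^{-\frac12}.
\end{equation}
Because $\phi\ge0$ on $(\e n)^{-1}\sfF_LB^n$, we have $\|\sfF_La\|_2\le\e n\phi(0)\le\e/2$. Each column of $\sfV_{X_L}$ has $\ell_1$ norm at most $\sqrt s$. Altogether,
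\begin{equation}\label{eq:a bounds}
\|a\|_2\le2,\qquad\|\sfF_La\|_2\le\frac\e2,\qquad\|\sfW_La\|_1\le\sqrt s.
\end{equation}
Moreover, every $x\in L$ satisfies
$$
\langle\sfU_Lx,y\rangle\ge\langle x,a\rangle-\langle\sfF_Lx,\sfF_La\rangle-N^{-\frac12}\ge-\phi(0)-\frac\e2-N^{-\frac12}\ge-\frac1{s^2}.
$$
Thus $y\in Y(X_L,H_{X_L})$. This reasoning applies to every body and to every $a$ in its set $L^\sharp$. So Lemma~\ref{lem:code} and~\eqref{eq:Ua} show that any two bodies $L,L'$ satisfy
\begin{equation}\label{eq:high dimension}
\forall x\in L,\ \forall a\in(L')^\sharp,\qquad\langle\sfW_Lx,\sfW_{L'}a\rangle\ge-\frac{32}{\sqrt s}-N^{-\frac12}.
\end{equation}

To use Lemma~\ref{lem:compress}, we discretize. The matrix $\sfJ_L=(\sfW_L,\sfF_L):\R^n\to\R^\Xi\oplus\R^n$ has at most $sN+n\le n^2$ nonzero rows. Place two bodies in the same class if their matrices $\sfJ_L$ have the same set of nonzero rows, and if the entries of these matrices and the coordinates of their points $p_1,\ldots,p_{n^2}$ agree after rounding down to multiples of $n^{-4}$. The number of classes is at most
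$$
(|\Xi|+n+1)^{n^2}(3n^5)^{2n^3}\le e^{n^4}.
$$
Let $\cA$ consist of one body from each class. For $\alpha\in\cA$, let $P_\alpha$ be the convex hull of its points $p_1,\ldots,p_{n^2}$. If $\alpha=\alpha(L)$ is the member of $\cA$ in the class of $L$, then
\begin{equation}\label{eq:discretization}
L\subset P_\alpha+\frac1nB^n\qquad\mathrm{and}\qquad\forall v\in2B^n,\quad\|(\sfJ_L-\sfJ_\alpha)v\|_1\le n^{-2}\|v\|_1\le\frac1n.
\end{equation}
Let $\{\sfT_\alpha\}_{\alpha\in\cA}$ be given by Lemma~\ref{lem:compress}, and define
$$
\widetilde L\eqdef\sfT_{\alpha(L)}(L-z_L).
$$

Fix two bodies $L,L'$, and write $\alpha=\alpha(L)$ and $\beta=\alpha(L')$. Take $x\in L$ and $a\in(L')^\sharp$, and choose $x^\circ\in P_\alpha$ with $\|x-x^\circ\|_2\le1/n$. By~\eqref{eq:a bounds} and~\eqref{eq:discretization}, the vectors $x^\circ$ and $a$ satisfy the hypotheses of Lemma~\ref{lem:compress}, and
$$
\big|\langle\sfW_\alpha x^\circ,\sfW_\beta a\rangle-\langle\sfW_Lx,\sfW_{L'}a\rangle\big|\le\frac5n.
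$$
Combining~\eqref{eq:compress}, \eqref{eq:small center} and~\eqref{eq:high dimension} with the bound $\|\sfT_\beta^{-1}\sfT_\alpha\|\le4/\e$, we obtain
$$
\big\langle\sfT_\beta^{-1}\sfT_\alpha(x-z_L),a\big\rangle\ge-\frac{32}{\sqrt s}-N^{-\frac12}-\frac5n-O(\sqrt\e)-\frac8\e\Big(\frac1n+n^{-\frac13}\Big)\ge-\frac{33}{\sqrt s}.
$$
By the bipolar theorem, $L'-z_{L'}$ is the set of those $v\in\R^n$ that satisfy $\langle v,a\rangle\ge-1/(3N)$ for all $a\in(L')^\sharp$. Therefore,
$$
\sfT_\beta^{-1}\sfT_\alpha(L-z_L)\subset\frac{99N}{\sqrt s}(L'-z_{L'}).
$$
This is~\eqref{eq:goal} with $R=198n/\sqrt s\asymp n\sqrt{\log\log n/\log n}$.\qed

\begin{remark}\label{rem:sharp}
{\em Let $M(n,R)$ be the least number of balls of radius $R$ that cover the compactum of convex bodies in $\R^n$. For large $n$ and $4\le R\le n/(300\log n)$ we have
$$
\log\log M(n,R)\asymp\frac nR.
$$
The lower bound is Theorem~\ref{thm:cover}. The upper bound follows from a theorem of Nasz\'odi~\cite{Nas19}, which was preceded by an unpublished note of Szarek~\cite{Sza14}. It states that if $L$ has its centroid at the origin and $0<\vartheta<1$, then there is a polytope $P$ with $O(n(1-\vartheta)^{-n}\log(e(1-\vartheta)^{-n}))$ vertices such that $\vartheta L\subset P\subset L$. For $\vartheta=2/R$ and $R$ as above, the number of vertices is $e^{O(n/R)}$. After a linear map we may assume that $B^n\subset L\subset n^2B^n$. Rounding the vertices of $P$ to $n^{-3}\Z^n$ then changes $P$ by a factor $1+o(1)$, and leaves $\exp(e^{O(n/R)})$ possible polytopes. In particular, $e^{n^{O(1)}}$ model bodies suffice to achieve the distance $O(n/\log n)$, and with this many bodies that order is optimal. The question that Theorem~\ref{thm:main} leaves open is whether a single body can do the same.}
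\end{remark}

\end{document}
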